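\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand{\H}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Div}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{roadmap}{Roadmap}
\numberwithin{equation}{section}

\title[The traveling salesman theorem for hypersurfaces in $\H_n$]{The traveling salesman theorem and Carleson's $\varepsilon^2$--conjecture for hypersurfaces in Heisenberg groups}
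\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a codimension--1 traveling salesman theorem in the Heisenberg groups $\H_n$, $n\ge 2$. An arbitrary bounded set lies on a separating surface of finite area if and only if a square integral of its vertical $\beta$--numbers is finite, and this integral, together with the diameter, determines the least area up to a constant factor. We also prove the Heisenberg version of Carleson's $\varepsilon^2$--conjecture. A main ingredient is a strong geometric lemma for all sets of finite perimeter. Its short proof also recovers the strong geometric lemma for intrinsic Lipschitz graphs and the Naor--Young vertical isoperimetric inequality.
\end{abstract}
\maketitle

\section{Introduction}

Jones's traveling salesman theorem \cite{Jones} says that the length of the shortest curve through a set $E\subset\R^2$ is comparable to
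\begin{equation}\label{e:jones}
\diam E+\int_0^\infty\int_{\R^2}\beta_E(x,r)^2\ud x\,\frac{\ud r}{r^2},
\end{equation}
where $\beta_E(x,r)$ measures how far $E\cap B(x,r)$ is from a line. The theorem has two halves. One bounds the $\beta$--numbers of every curve of finite length, and the other builds a curve from the $\beta$--numbers of an arbitrary set. For surfaces in Euclidean space, David and Semmes \cite{DS} treated Ahlfors regular sets. A theorem for general sets came much later, in the work of Azzam and Schul \cite{AS}, Villa \cite{Villa} and Hyde \cite{Hyde}.

In the Heisenberg group $\H_n$, the problem for curves was studied in \cite{FFP,LS,Li}. Hypersurfaces in $\H_n$ have Hausdorff dimension
$$m=2n+1,$$
and their flat models are the vertical planes. Chousionis, Li and Young \cite{CLY} proved that when $n\ge2$, the $L_2$ $\beta$--numbers of an intrinsic Lipschitz graph satisfy a square Carleson condition, called the strong geometric lemma. They later showed that this fails in $\H_1$ \cite[Theorem 1.2]{CLY2}. The condition is now known to characterize the Ahlfors regular sets of codimension 1 on which the Riesz transform is bounded \cite{Cao}. These results take the size of the set as given. In this paper we answer the question that Jones's theorem answers in the plane: which subsets of $\H_n$ lie on a hypersurface of finite area, and how large must that area be?

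We first need a class of surfaces. Let $0<\kappa<1$. A compact set $\Sigma\subset\H_n$ with more than one point is a \emph{$\kappa$--separating surface} if
$$|U\cap B(x,r)|\le(1-\kappa)|B(x,r)|$$
for every $x\in\Sigma$, every $0<r\le\diam\Sigma$ and every component $U$ of $\H_n\setminus\Sigma$. Here $|\cdot|$ is Haar measure. This is a weak form of Semmes's Condition B (see \cite{FOR}), with no upper bound on the measure of $\Sigma$. It plays the part that connectedness plays for curves. In particular, we will see that separating surfaces of finite area are rectifiable.

Next we need $\beta$--numbers for sets that carry no measure. The \emph{shadow} of $E\subset\H_n$ relative to a vertical plane $L$ is
$$\Sh(E,L)=\{y\in\H_n: d(y,E)<\tfrac12 d(y,L)\}.$$
We define
\begin{equation}\label{e:beta}
\beta_E(x,r)^2=\inf_L\; r^{-m-1}\int_{B(x,r)\cap\Sh(E,L)}\frac{d(y,L)}{r}\ud y,
\end{equation}
where $L$ ranges over the vertical planes. A piece of surface of area $a$ at height $t$ over $L$ casts a shadow of volume about $at$ and contributes about $at^2r^{-m-2}$, so \eqref{e:beta} is a version of the usual $L_2$ $\beta$--number. It is monotone in $E$, and it serves the same purpose as Hyde's coefficient \cite{Hyde}. The counterpart of \eqref{e:jones} is
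$$\cJ(E)=(\diam E)^m+\int_0^\infty\int_{\H_n}\beta_E(x,r)^2\ud x\,\frac{\ud r}{r^2}.$$

\begin{thm}\label{t:tst}
Let $E\subset\H_n$ be any bounded set with more than one point.
\begin{enumerate}
\item Let $n\ge1$. If $\cJ(E)<\infty$, then $E$ lies on a $\kappa_n$--separating surface $\Sigma$ with $\cH^m(\Sigma)\lesssim\cJ(E)$, where $\kappa_n>0$ depends only on $n$.
\item Let $n\ge2$. If $E$ lies on a $\kappa$--separating surface $\Sigma$, then $\cJ(E)\lesssim_\kappa\cH^m(\Sigma)$.
\end{enumerate}
Thus, for $n\ge 2$,
$$\cJ(E)\approx\inf\{\cH^m(\Sigma):\Sigma\supset E\text{ is a $\kappa_n$--separating surface}\},$$
and $\cH^m(\Sigma)\approx_\kappa\cJ(\Sigma)$ for every $\kappa$--separating surface $\Sigma$.
\end{thm}

Part (2) contains the main theorem of \cite{CLY} and is false for $n=1$; see Remark~\ref{r:cly}. We deduce it from an estimate that requires no separation. Call $h\colon\H_n\to\R$ a \emph{height function} if it is the signed distance to a vertical plane. For a measurable set $\Omega$, let
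\begin{equation}\label{e:b}
b_\Omega(x,r)^2=\inf_h\; r^{-m-2}\int_{B(x,r)\cap(\Omega\sd\{h>0\})}|h|,
\end{equation}
where $h$ ranges over the height functions.

\begin{thm}\label{t:per}
Let $n\ge2$. For every $\Omega\subset\H_n$ of finite horizontal perimeter $P(\Omega)$,
$$\int_0^\infty\int_{\H_n}b_\Omega(x,r)^2\ud x\,\frac{\ud r}{r^2}\lesssim P(\Omega).$$
\end{thm}

This also implies the vertical isoperimetric inequality of Naor and Young \cite{NY}, with a constant depending on $n$; see Remark~\ref{r:ny}.

Our last theorem concerns a square function which only sees spheres. Carleson conjectured that the tangent points of a Jordan curve are, up to a null set, the points $x$ at which the curve cuts the circles around $x$ into two half circles with a square integrable error. Bishop \cite{Bishop} proved one implication, and Jaye, Tolsa and Villa \cite{JTV} proved the other. Fleschler, Tolsa and Villa \cite{FTV} formulated and proved a version in all Euclidean spaces, and we use their coefficient.

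Let $\Omega^+,\Omega^-\subset\H_n$ be disjoint Borel sets. Let $\sigma_{x,r}$ be the measure on the Kor\'anyi sphere $\partial B(x,r)$ given by polar coordinates, so that $|A|=\int_0^\infty\sigma_{x,r}(A)\ud r$. For a height function $h$, let
$$D_h=(\{h>0\}\setminus\Omega^+)\cup(\{h<0\}\setminus\Omega^-),\qquad\text{and let}\qquad\varepsilon(x,r)=\inf_{h(x)=0}r^{-m}\sigma_{x,r}(D_h).$$
We call $x$ a \emph{tangent point} if there is a height function $h$ with $h(x)=0$ such that for every $\lambda>0$ and all sufficiently small $r$,
$$\{p\in B(x,r):\pm h(p)>\lambda d(x,p)\}\subset\Omega^\pm.$$
A set is \emph{rectifiable} if countably many intrinsic $C^1$ hypersurfaces cover it up to an $\cH^m$--null set \cite{FSS}.

\begin{thm}\label{t:eps}
Let $n\ge2$, let $\Omega^\pm\subset\H_n$ be disjoint Borel sets, and let
$$\cE=\Big\{x\in\H_n:\int_0^1\varepsilon(x,r)^2\,\frac{\ud r}{r}<\infty\Big\}.$$
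\begin{enumerate}
\item The set $\cE$ is rectifiable.
\item $\cH^m$--almost every tangent point belongs to $\cE$.
\item Suppose that $\Omega^\pm$ are open, and that there is a $\kappa>0$ such that $|B(x,r)\setminus\Omega^\pm|\ge\kappa|B(x,r)|$ for both signs, all $x\notin\Omega^+\cup\Omega^-$ and all $r\le1$. Then $\cH^m$--almost every point of $\cE$ is a tangent point.
\end{enumerate}
\end{thm}

Some thickness is needed in (3), because the square function does not detect sets of measure zero.

The proof in \cite{CLY} slices a graph and applies the Dorronsoro theorem of F\"assler and Orponen \cite{FO}, and the proof in \cite{NY} uses corona decompositions. Our proof of Theorem~\ref{t:per} uses neither. We integrate the horizontal normal over dyadic cubes and observe that the lengths of the resulting vectors telescope, as the lengths of inscribed polygons do in \cite{Jones,Oki}. This controls the tangential horizontal derivatives of $\one_\Omega$ in a weak norm. When $n\ge2$, the vertical derivative is a commutator of two of these, so it is controlled as well. The loss from using a weak norm is absorbed at a smaller scale.

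The Euclidean proofs of Theorem~\ref{t:tst}(1) rely on the bi-Lipschitz parametrizations of David and Toro \cite{DT}. We avoid parametrizations by building our surfaces as level sets and estimating their area with the first variation formula. Our treatment of the places where $E$ is sparse is modeled on the good and bad balls of Edelen, Naber and Valtorta \cite{ENV} and on the restricted content of \cite{Hyde}.

The difficulty in Theorem~\ref{t:eps}, as in \cite{JTV,FTV}, is that the best half-space on $\partial B(x,r)$ may vary wildly with $r$. Like those papers, we use spheres with different centers to rule this out. In $\H_n$ the intersection of two spheres is curved enough that two centers suffice, and they give a linear estimate.

\begin{roadmap}
Section~\ref{s:prelim} contains notation and elementary estimates. We prove Theorem~\ref{t:per} in Section~\ref{s:per}. In Section~\ref{s:reif} we build a surface from a coherent family of planes, and in Section~\ref{s:tst} we prove Theorem~\ref{t:tst}. Section~\ref{s:eps} reduces Theorem~\ref{t:eps} to a lemma about spheres with two centers, which is proved in Section~\ref{s:two}.
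\end{roadmap}

\section{Preliminaries}\label{s:prelim}

We write $\H_n=\R^{2n}\times\R$ with the product
$$(v,z)(v',z')=(v+v',\,z+z'+\omega(v,v')/2),$$
where $\omega$ is the standard symplectic form, and we let $\pi(v,z)=v$. We identify $v\in\R^{2n}$ both with the point $(v,0)$ and with the corresponding left-invariant vector field. The standard basis is $X_1,\dots,X_n,Y_1,\dots,Y_n$, and $Z=\partial_z=[X_1,Y_1]$. The symbols $\nabla$ and $\Div$ denote the horizontal gradient and divergence. We use the Kor\'anyi metric $d(p,q)=\|p^{-1}q\|$, where $\|(v,z)\|^4=|v|^4+16z^2$. Balls are open and connected, and $|B(x,r)|\approx r^{m+1}$. The unitary group acts by isometric automorphisms. Implicit constants depend only on $n$ and on the parameters shown in subscripts.

A vertical plane is the preimage under $\pi$ of an affine hyperplane. The height functions are the functions $h(p)=\nu_h\cdot\pi(p)-s$ with $|\nu_h|=1$ and $s\in\R$. They are $1$--Lipschitz and satisfy $h(pv)=h(p)+\nu_h\cdot v$. We write
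$$\|g\|_{x,r}=r^{-1}\sup_{B(x,r)}|g|.$$
For affine functions of $\pi$, these norms are comparable on nearby balls of comparable radii.

We write $\beta_E(x,r;h)$ and $b_\Omega(x,r;h)$ for the coefficients \eqref{e:beta} and \eqref{e:b} computed with a given $h$ and $L=\{h=0\}$. Both increase, up to a constant factor, when the ball is replaced by a larger ball of comparable radius. The infimum in \eqref{e:b} is attained by some $h$ with $|h(x)|\le r$, which we call \emph{optimal}. We have $\beta_E\lesssim1$ and $b_\Omega\lesssim1$.

\begin{lemma}\label{l:basic}
Let $B=B(x,r)$ and let $h,h'$ be height functions.
\begin{enumerate}
\item $|B\cap(\Omega\sd\{h>0\})|\lesssim b_\Omega(x,r;h)\,r^{m+1}$.
\item $b_\Omega(x,r;h')\lesssim b_\Omega(x,r;h)+\|h-h'\|_{x,r}$.
\item If $c>0$ and $|h(x)|\le(1-c)r$, then $\min\{1,\|h-h'\|_{x,r}\}\lesssim_c r^{-m-1}|B\cap\{hh'<0\}|$.
\item There is a $c_0>0$ such that if $|\Omega\cap B(x,3r)|\le c_0r^{m+1}$, then $|\Omega\cap B|\lesssim b_\Omega(x,3r)^2r^{m+1}$.
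\end{enumerate}
\end{lemma}
\begin{proof}
Take $r=1$. Since $|B\cap\{|h|\le t\}|\lesssim t$, every $A\subset B$ satisfies $|A|^2\lesssim\int_A|h|$. This gives (1).

For (2), let $t=\|h-h'\|_{x,1}$. A point of $B\cap(\Omega\sd\{h'>0\})$ either lies in $\Omega\sd\{h>0\}$, where we use $|h'|\le|h|+t$ and (1), or satisfies $|h'|\le t$.

For (3), choose $p\in\{h=0\}$ with $B(p,c)\subset B$. A definite proportion of the points $q\in\{h=0\}\cap B(p,c/2)$ satisfy $|h'(q)|\gtrsim_c\min_\pm\|h\mp h'\|_{x,1}$. For each such $q$, one of the two segments $q(\pm s\nu_h)$, $0<s<\min\{|h'(q)|,c/2\}$, lies in $\{hh'<0\}$. This proves (3) unless $h'$ is close to $-h$, and in that case (3) is clear.

For (4), we may assume that $b_\Omega(x,3)$ is small. Let $h$ be optimal for $B(x,3)$. By (1), the set $\{h>0\}\cap B(x,3)$ has small measure, so $h(x)\le-2$. Then $h\le-1$ on $B$, and (4) follows.
\end{proof}

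\begin{lemma}\label{l:shadow}
Let $\beta=\beta_E(x,r;h)$ be sufficiently small.
\begin{enumerate}
\item $|h|\lesssim\beta^{2/(m+2)}r$ on $E\cap B(x,r/2)$.
\item If $\mu$ is a measure on $E\cap B(x,r/2)$ with $\mu(B(y,|h(y)|))\le\Lambda|h(y)|^m$ for all $y$, then $\int h^2\ud\mu\lesssim\Lambda\beta^2r^{m+2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p\in E\cap B(x,r/2)$ and $t=|h(p)|>0$. The ball $W_p=B(p,\min\{t,r\}/4)$ lies in $B(x,r)$ and in the shadow, and $\frac34t\le|h|\le\frac54t$ on it. Hence $t\min\{t,r\}^{m+1}\lesssim\beta^2r^{m+2}$, which gives (1). Now $t\le r$, so $h(p)^2\approx\int_{W_p}|h|^{1-m}$. Since $y\in W_p$ implies $p\in B(y,|h(y)|)$, Fubini's theorem gives (2).
\end{proof}

The same lower bound and Fatou's lemma show that the infimum in \eqref{e:beta} is attained when $x\in E$.

The perimeter measure $P(\Omega,\cdot)$ is the total variation of the distribution $\nabla\one_\Omega$. Total variation on an open set is lower semicontinuous under local $L_1$ convergence. By the relative isoperimetric inequality \cite{GN}, there is a $C_*\ge 1$ such that
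\begin{equation}\label{e:iso}
\min\{|B(x,r)\cap\Omega|,|B(x,r)\setminus\Omega|\}\lesssim r\,P(\Omega,B(x,C_*r)).
\end{equation}
Let $\partial_*\Omega$ be the set of points at which $\Omega$ has neither density $0$ nor density $1$. We use the structure theorem of Franchi, Serapioni and Serra Cassano.

\begin{thm}[\cite{FSS}]\label{t:fss}
If $\Omega$ has locally finite perimeter, then $\partial_*\Omega$ is rectifiable and $P(\Omega,\cdot)\approx\cH^m|_{\partial_*\Omega}$. At $\cH^m$--almost every point of $\partial_*\Omega$, the blow-ups of $\Omega$ converge locally in measure to a single vertical half-space through that point.
\end{thm}

Finally, the sphere $\partial B(x,r)$ is a compact smooth hypersurface. We use the standard facts that $\cH^m(\partial B(x,r))\approx r^m$, and that each side of the sphere occupies a definite proportion of $B(p,s)$ whenever $p\in\partial B(x,r)$ and $s\le r$.

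\section{The strong geometric lemma for sets of finite perimeter}\label{s:per}

Fix $\Omega$ with $P(\Omega)<\infty$. We write $b=b_\Omega$ and $\mu=\nabla\one_\Omega$. Thus $\mu$ is a finite $\R^{2n}$--valued measure, and $\mu(\psi)=-\int_\Omega\nabla\psi$ for compactly supported Lipschitz functions $\psi$. We define a weak form of the excess by
$$e(x,r)=\min_{|\nu|=1}\ \sup_\psi\ r^{-m}\big(|\mu(\psi)|-\nu\cdot\mu(\psi)\big),$$
where $\psi$ ranges over the nonnegative $r^{-1}$--Lipschitz functions that vanish outside $B(x,r)$.

\begin{lemma}\label{l:excess}
$\displaystyle\int_0^\infty\int_{\H_n}e(x,r)\ud x\,\frac{\ud r}{r^2}\lesssim P(\Omega)$.
\end{lemma}
\begin{proof}
By \cite[Theorem 4.1]{HK}, there are $\theta\in(0,1)$ and finitely many dyadic systems with the following properties. Each system is a nested sequence of Borel partitions of $\H_n$, the $k$th of which consists of cubes of diameter $\lesssim\theta^k$. Every ball $B(x,r)$ lies in a cube $Q$ of one of the systems, of a generation $k$ with $\theta^k\approx r$.

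Fix such a ball and cube, and choose a unit vector $\nu$ with $\nu\cdot\mu(Q)=|\mu(Q)|$. Summing over the subcubes $Q'\subset Q$ of generation $k+j$, let
$$\Delta_j(Q)=\sum_{Q'}\big(|\mu(Q')|-\nu\cdot\mu(Q')\big)=\sum_{Q'}|\mu(Q')|-|\mu(Q)|.$$
Given an admissible $\psi$, let $\psi_{-1}=0$, and for $j\ge0$ let $\psi_j$ be equal to $\inf_{Q'}\psi$ on each cube $Q'$ of generation $k+j$. Then $\psi=\sum_{j\ge0}(\psi_j-\psi_{j-1})$ and $0\le\psi_j-\psi_{j-1}\lesssim\theta^j\one_Q$. The function $v\mapsto|v|-\nu\cdot v$ is nonnegative and sublinear, so
$$r^me(x,r)\lesssim\sum_{j\ge0}\theta^j\Delta_j(Q).$$
The pairs $(x,r)$ assigned to $Q$ have measure $\lesssim\theta^{km}$ with respect to $\ud x\ud r/r^2$. In each system, the sum $M_k$ of $|\mu(Q)|$ over the cubes of generation $k$ is nondecreasing in $k$ and at most $P(\Omega)$. Hence
$$\sum_Q\Delta_j(Q)=\sum_k(M_{k+j}-M_k)\le jP(\Omega).$$
Since $\sum_j j\theta^j<\infty$, the lemma follows.
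\end{proof}

\begin{lemma}\label{l:recursion}
Let $n\ge2$ and $0<\rho\le\frac1{100}$. Then
$$b(\zero,1)^2\le C_\rho\, e(\zero,10)+C\int_{B(\zero,2)}b(x,6\rho)^2\ud x,$$
where $C$ does not depend on $\rho$.
\end{lemma}
\begin{proof}
Let $A$ be the integral on the right and let $\delta^2=e(\zero,10)$. We may assume that $\delta$ is small in terms of $\rho$. After a unitary rotation, the minimizing vector $\nu$ is $Y_n$. Let $y=\nu\cdot\pi$.

Fix a smooth function $\phi$ of the Kor\'anyi norm which has integral $1$, is positive on $B(\zero,1)$ and vanishes elsewhere. Let $\phi_\rho$ be its rescaling to $B(\zero,\rho)$ with integral $1$, and let
$$u(x)=\int_\Omega\phi_\rho(x^{-1}p)\ud p,\qquad\Phi(t)=\int_{\{y>-t\}}\phi.$$
The function $\Phi$ is nondecreasing, with $\Phi(-1)=0$, $\Phi(0)=\frac12$, $\Phi(1)=1$ and $\Phi'(0)>0$. If $h$ is optimal for $B(x,5\rho)$, then by Lemma~\ref{l:basic}(1),
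\begin{equation}\label{e:profile}
|u(x')-\Phi(h(x')/\rho)|\lesssim b(x,5\rho)\qquad\text{for }x'\in B(x,4\rho).
\end{equation}

\emph{Step 1: $u$ is almost a monotone function of $y$.} We claim that
\begin{equation}\label{e:mono}
u(p)\le u(q)+C_\rho\delta\qquad\text{whenever }p,q\in B(\zero,3)\text{ and }y(p)\le y(q).
\end{equation}
Let $\psi\ge0$ be $1$--Lipschitz and vanish outside $B(\zero,10)$. Then $|\mu(\psi)|\lesssim1$ and $|\mu(\psi)|-\nu\cdot\mu(\psi)\lesssim\delta^2$. Therefore $\nu\cdot\mu(\psi)\gtrsim-\delta^2$, and
\begin{equation}\label{e:tangential}
|w\cdot\mu(\psi)|\lesssim\delta\qquad\text{for all unit vectors }w\perp\nu.
\end{equation}
By taking positive and negative parts, \eqref{e:tangential} holds for $\psi$ of any sign. Since $n\ge2$, both $X_1$ and $Y_1$ are orthogonal to $\nu$. For smooth $\psi$ supported in $B(\zero,10)$, we obtain
\begin{equation}\label{e:vertical}
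\Big|\int_\Omega Z\psi\Big|=\big|X_1\cdot\mu(Y_1\psi)-Y_1\cdot\mu(X_1\psi)\big|\lesssim\delta\|\psi\|_{C^2}.
\end{equation}

Write $qp^{-1}=(w,z)$, so that $w\cdot\nu\ge0$. For $0\le t\le1$, let $p_t=(tw,tz)p$ and $\psi_t=\phi_\rho(p_t^{-1}\,\cdot)$. These functions are supported in $B(\zero,10)$. The right-invariant vector field generated by $(w,z)$ has the form $w+aZ$, where $a$ is an affine function of $\pi$ with bounded coefficients. Thus
$$\frac{\ud}{\ud t}u(p_t)=w\cdot\mu(\psi_t)-\int_\Omega Z(a\psi_t)\ge-C_\rho\delta,$$
which proves \eqref{e:mono}.

\emph{Step 2: outside a slab.} Choose $c_1\in(0,\frac14)$ so small that Lemma~\ref{l:basic}(4) gives
\begin{equation}\label{e:small}
|\Omega\cap B(x,\rho/6)|\lesssim\rho^{m+1}b(x,6\rho)^2\qquad\text{if }u(x)\le c_1.
\end{equation}
The same bound holds for the complement of $\Omega$ if $u(x)\ge1-c_1$. For $|s|\le2$, let $g(s)=u(s\nu)$, and let
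$$s_-=\sup\{s:g(s)\le c_1/2\},\qquad s_+=\inf\{s:g(s)\ge1-c_1/2\},$$
with $s_-=-2$ or $s_+=2$ if the set in question is empty. By \eqref{e:mono}, $s_-\le s_+$. Moreover, on $B(\zero,2)$ we have $u\le c_1$ where $y<s_-$, and $u\ge1-c_1$ where $y>s_+$. If $y(p)<s_-$, then at least half of $B(p,\rho/6)$ lies in $\{y<s_-\}$. Integrating \eqref{e:small} and its counterpart therefore gives
$$|B(\zero,1)\cap\{y<s_-\}\cap\Omega|+|B(\zero,1)\cap\{y>s_+\}\setminus\Omega|\lesssim A.$$
Let $S=B(\zero,1)\cap\{s_-<y<s_+\}$. It remains to find $s_0\in[s_-,s_+]$ with
\begin{equation}\label{e:slab}
\int_{S\cap(\Omega\sd\{y>s_0\})}|y-s_0|\lesssim A+C_\rho\delta^2.
\end{equation}
We may assume that $S\neq\emptyset$.

\emph{Step 3: a thick slab.} Suppose that $s_+-s_->4\rho$. We claim that $b(x,5\rho)\gtrsim1$ for all $x\in S$. Then $|S|\lesssim A$, and \eqref{e:slab} holds for every $s_0$.

If $x\in S$, then $c_1/4\le u(x)\le1-c_1/4$. Suppose that $b(x,5\rho)$ is small, and let $h$ be optimal. By \eqref{e:profile}, $|h(x)|<\rho$. Let $x_\pm=x(\pm2\rho\nu_h)$. By \eqref{e:profile} again, $u(x_+)$ is close to $1$ and $u(x_-)$ is close to $0$. By \eqref{e:mono}, $s_+\le y(x_+)$ and $s_-\ge y(x_-)$. Thus $s_+-s_-\le4\rho$, a contradiction.

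\emph{Step 4: a thin slab.} Suppose that $s_+-s_-\le4\rho$. Since $S\neq\emptyset$, we have $s_\pm\in(-2,2)$, so $g(s_0)=\frac12$ for some $s_0\in[s_-,s_+]$. Let $x\in B(\zero,\frac32)$ with $y(x)=s_0$, let $h$ be optimal for $B(x,5\rho)$, and let $t=b(x,5\rho)+C_\rho\delta$. We claim that
$$\|h-(y-s_0)\|_{x,5\rho}\lesssim t.$$
We may assume that $t$ is small. By \eqref{e:profile} and \eqref{e:mono},
$$\Phi(h(x)/\rho+\nu_h\cdot v)=\tfrac12+O(t)\qquad\text{for all }v\perp\nu\text{ with }|v|\le1.$$
Hence $|h(x)|\lesssim t\rho$ and $\nu_h=\pm\nu+O(t)$. The sign is positive, because $u(x(\rho\nu))\ge\frac12-C_\rho\delta$. This proves the claim, and Lemma~\ref{l:basic}(2) gives $b(x,5\rho;y-s_0)\lesssim t$.

Let $\{x_i\}$ be a maximal $\rho$--separated subset of $B(\zero,\frac32)\cap\{y=s_0\}$. The balls $B(x_i,5\rho)$ cover $S$ and the balls $B(x_i,\rho/2)$ are disjoint. The left side of \eqref{e:slab} is thus at most a constant times
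\[\rho^{m+2}\sum_i\big(b(x_i,5\rho)^2+C_\rho\delta^2\big)\lesssim\rho A+C_\rho\delta^2.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:per}]
Let $I(r)=r^{-1}\int b(x,r)^2\ud x$ and $J(r)=r^{-1}\int e(x,10r)\ud x$. By \eqref{e:iso}, $b(x,r)^2\lesssim r^{-m}P(\Omega,B(x,C_*r))$, so $I(r)\lesssim P(\Omega)$ for all $r$. Translating, rescaling and integrating Lemma~\ref{l:recursion} gives
$$I(r)\le C_\rho J(r)+C\rho\,I(6\rho r).$$
Fix $\rho$ with $C\rho\le\frac12$. Since $I$ is bounded, iteration gives $I(r)\lesssim\sum_{j\ge0}2^{-j}J((6\rho)^jr)$. Now integrate against $\ud r/r$ and apply Lemma~\ref{l:excess}.
\end{proof}

\begin{remark}\label{r:ny}
Let $\Omega_r=\Omega\cdot(0,r^2)$, and note that vertical half-spaces are invariant under this translation. The density of $\Omega\sd\Omega_r$ in $B(x,r)$ is $\lesssim b(x,9r)$ by Lemma~\ref{l:basic}(1). By Lemma~\ref{l:basic}(4) and \eqref{e:iso}, it is $\lesssim b(x,9r)^2$ outside a set of $x$ of measure $\lesssim rP(\Omega)$. Hence $|\Omega\sd\Omega_r|^2\lesssim r^2P(\Omega)I(9r)$, and
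$$\int_0^\infty\frac{|\Omega\sd\Omega_r|^2}{r^2}\,\frac{\ud r}{r}\lesssim P(\Omega)^2.$$
This is the inequality of Naor and Young \cite{NY}.
\end{remark}

\section{Surfaces from coherent families of planes}\label{s:reif}

In this section $n\ge1$. Let $E\subset\H_n$ be nonempty with $\diam E<1$, let $0<\rho\le\frac1{100}$, and let $r_k=\rho^k$. Choose nested maximal $r_k$--separated sets $\cN_0\subset\cN_1\subset\dots\subset E$. A \emph{node} of generation $k$ is a pair $Q=(k,x_Q)$ with $x_Q\in\cN_k$. We write $r_Q=r_k$ and $B_Q=B(x_Q,r_Q/6)$. The \emph{parent} of $Q$ is a node of generation $k-1$ whose center is nearest to $x_Q$. We use the following facts.
\begin{itemize}
\item The centers of the descendants of $Q$ lie in $B(x_Q,2r_Q)$.
\item If neither of two distinct nodes $Q,Q'$ descends from the other, then $B_Q\cap B_{Q'}=\emptyset$. Indeed, a node of the next generation whose center is in $B(x_Q,r_Q/2)$ is a child of $Q$, so $d(x_Q,x_{Q'})\ge\frac13\max\{r_Q,r_{Q'}\}$.
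\item By K\H{o}nig's lemma, every point of $\overline E$ is the limit of the centers along an infinite branch. If a set of nodes satisfies $\sum r_Q^m<\infty$, then the limits of the branches that meet it infinitely often form an $\cH^m$--null set.
\end{itemize}

The \emph{neighbors} of $Q$ are the nodes $Q'$ of the same generation with $d(x_Q,x_{Q'})\le20r_Q$, together with their children. A \emph{tree} with top $R$ is a set $T$ of nodes which contains $R$ and the parent of each of its other elements, all of which descend from $R$. A \emph{leaf} of $T$ is a node $S\notin T$ whose parent is in $T$. Given height functions $h_Q$ for $Q\in T$, let
\begin{equation}\label{e:alpha}
\alpha_Q=\max_{Q'}\ \min_\pm\|h_Q\mp h_{Q'}\|_{x_Q,5r_Q},
\end{equation}
where $Q'$ ranges over the neighbors of $Q$ in $T$. The family is \emph{$\eta$--coherent} if for all $Q\in T$,
$$\alpha_Q\le\eta\qquad\text{and}\qquad|h_Q|\le\eta r_Q\text{ on }E\cap B(x_Q,2r_Q).$$

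\begin{prop}\label{p:reif}
Let $(h_Q)_{Q\in T}$ be $\eta$--coherent, with $\eta$ small in terms of $\rho$. Choose the signs of the $h_Q$ so that each normal is close to that of its parent. Then there is a continuous function $G\colon\H_n\to\R$ such that $P_T=P(\{G>0\},\cdot)$ is locally finite and the following hold.
\begin{enumerate}
\item $\|G-h_Q\|_{x_Q,5r_Q}\lesssim_\rho\eta$ for all $Q\in T$.
\item If $|G(p)|\le r/8$, then $B(p,r)$ contains a ball of radius $r/4$ on which $G>0$ and one on which $G<0$.
\item $P_T(B_S)\gtrsim r_S^m$ whenever the parent of $S$ is in $T$.
\item $P_T(B(x_R,10r_R))\le Cr_R^m+C_\rho\sum_{Q\in T}\alpha_Q^2r_Q^m$.
\end{enumerate}
In particular, $\Gamma_T=\{G=0\}$ is rectifiable, and
\begin{equation}\label{e:reif}
\cH^m(\Gamma_T\cap B(x_R,10r_R))+\sum_{\text{leaves }S}r_S^m\le C_0r_R^m+C_\rho\sum_{Q\in T}\alpha_Q^2r_Q^m.
\end{equation}
The constants $C$ and $C_0\ge1$, and the constant in (3), do not depend on $\rho$.
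\end{prop}
\begin{proof}
Rescale so that $r_R=1$, and let $T_k$ be the set of $Q\in T$ with $r_Q=r_k$. The parents of two neighbors of the same generation are neighbors. It follows by induction on $k$ that the minimum in \eqref{e:alpha} is always attained by $h_Q-h_{Q'}$.

Let $\psi_Q$ be a translated and rescaled smooth bump function with $\one_{B(x_Q,5r_Q)}\le\psi_Q\le\one_{B(x_Q,6r_Q)}$. Order each $T_k$ and let $\phi_Q=\psi_Q\prod_{Q'<Q}(1-\psi_{Q'})$. Then $\sum_{Q\in T_k}\phi_Q\le1$, with equality on the balls $B(x_Q,5r_k)$. Define
$$G_0=h_R,\qquad G_{k+1}=G_k+\sum_{Q\in T_{k+1}}\phi_Q\,(h_Q-G_k).$$
The difference $G_{k+1}-G_k$ has compact support in $\bigcup_{Q\in T_k}B(x_Q,2r_k)$. For $Q\in T_k$, both $G_k$ and $G_{k+1}$ are smooth convex combinations on $B(x_Q,5r_k)$ of the $h_{Q'}$ with $Q'$ a neighbor of $Q$. So for $0\le t\le1$, the function $G^t=(1-t)G_k+tG_{k+1}$ satisfies
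\begin{equation}\label{e:derivs}
|\nabla^j(G^t-h_Q)|\lesssim_\rho\alpha_Qr_k^{1-j}\qquad\text{on }B(x_Q,5r_k),\quad j=0,1,2.
\end{equation}
Hence $G_k$ converges uniformly to a function $G$ with $|G-G_k|\lesssim_\rho\eta r_k$, and (1) holds. Outside $B(x_R,5)$ we have $G=h_R$.

By \eqref{e:derivs} and induction, $\big||\nabla G_k|-1\big|+r_k|\nabla^2G_k|\lesssim_\rho\eta$ on all of $\H_n$. Given $p$ and $r$, take the least $k\ge0$ with $r_k\le r$, and let $\nu$ be the direction of $\nabla G_k(p)$. Integrating along horizontal curves, we find
$$|G(q)-G(p)-\nu\cdot(\pi(q)-\pi(p))|\lesssim_\rho\eta r\qquad\text{for }q\in B(p,r).$$
So (2) holds with the balls centered at $p(\pm r\nu/2)$. If the parent of $S$ is in $T$, then $|G(x_S)|\lesssim_\rho\eta r_S$. Thus (3) follows from (2) and \eqref{e:iso}.

To prove (4), let $\Theta\colon\R\to[0,1]$ be smooth and nondecreasing, and let $U=B(x_R,10)$. Write $\dot G=G_{k+1}-G_k$ and $\nu^t=\nabla G^t/|\nabla G^t|$. Then
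$$\frac{\ud}{\ud t}\int_U|\nabla(\Theta\circ G^t)|=\int_U\nu^t\cdot\nabla\big(\Theta'(G^t)\dot G\big)=-\int_U\Theta'(G^t)\,\dot G\,\Div\nu^t.$$
Let $Q\in T_k$. By \eqref{e:derivs}, we have $|\dot G\Div\nu^t|\lesssim_\rho\alpha_Q^2$ and $\nu_{h_Q}\cdot\nabla G^t\ge\frac12$ on $B(x_Q,5r_k)$. If $\zeta$ is a bump function supported in this ball and equal to $1$ on $B(x_Q,2r_k)$, then
$$\int_{B(x_Q,2r_k)}\Theta'(G^t)\le2\int\zeta\,\nu_{h_Q}\cdot\nabla(\Theta\circ G^t)\le2\int|\nabla\zeta|\lesssim r_k^m.$$
Likewise, $\int_U|\nabla(\Theta\circ G_0)|\le C$. Integrating in $t$ and summing over the generations, we get
$$\int_U|\nabla(\Theta\circ G_k)|\le C+C_\rho\sum_{Q\in T}\alpha_Q^2r_Q^m.$$
Let $k\to\infty$ and then let $\Theta\to\one_{(0,\infty)}$. This gives (4). We will only use trees for which the sum in (4) is finite, and we take this as part of the hypothesis; then $P_T$ is locally finite.

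By (2), $\Gamma_T=\partial_*\{G>0\}$. The last assertions follow from Theorem~\ref{t:fss}, from (3) and (4), and from the disjointness of the balls $B_S$ of the leaves.
\end{proof}

\section{The traveling salesman theorem}\label{s:tst}

\subsection{The $\beta$--numbers of a separating surface}

\begin{proof}[Proof of Theorem~\ref{t:tst}(2)]
By monotonicity, we may assume that $E=\Sigma$ and $\cH^m(\Sigma)<\infty$. Then $|\Sigma|=0$. Let $U_i$ be the components of $\H_n\setminus\Sigma$. There are at least two of them.

Cover $\Sigma$ by finitely many small balls whose radii satisfy $\sum r_j^m\lesssim\cH^m(\Sigma)+o(1)$. There is a Lipschitz function $\psi\colon\H_n\to[0,1]$ which vanishes on these balls, equals $1$ outside their doubles, and has $\int|\nabla\psi|\lesssim\sum r_j^m$. Since $\sum_i\int|\nabla(\psi\one_{U_i})|=\int|\nabla\psi|$, lower semicontinuity gives
\begin{equation}\label{e:sumper}
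\sum_iP(U_i)\lesssim\cH^m(\Sigma).
\end{equation}
For $x\in\Sigma$ and $r\le\diam\Sigma$, separation and \eqref{e:iso} give
\begin{equation}\label{e:lower}
\sum_iP(U_i,B(x,C_*r))\gtrsim\frac\kappa r\sum_i|U_i\cap B(x,r)|\approx\kappa r^m.
\end{equation}
In particular, $(\diam\Sigma)^m\lesssim_\kappa\cH^m(\Sigma)$.

A plane through $x$ shows that $\beta_\Sigma(x,r)=0$ if $d(x,\Sigma)\ge\frac32r$. A plane through a point of $\Sigma$ shows that $\beta_\Sigma(x,r)^2\lesssim(\diam\Sigma/r)^{m+2}$. So the radii $r>\diam\Sigma$ contribute $\lesssim(\diam\Sigma)^m$ to $\cJ(\Sigma)$. By Theorem~\ref{t:per} and \eqref{e:sumper}, it now suffices to prove that
\begin{equation}\label{e:betab}
\beta_\Sigma(x,r)^2\lesssim_\kappa\sum_ib_{U_i}(x,21r)^2\qquad\text{when }r\le\diam\Sigma\text{ and }d(x,\Sigma)<\tfrac32r.
\end{equation}

Take $r=1$. Let $s^2$ be the sum on the right, which we may assume to be small, and let $h_i$ be optimal for $U_i$ in $B(x,21)$. At most two indices satisfy $h_i(x)>-4$. Otherwise, two such indices would have normals with $\nu_i\cdot\nu_j\ge-\frac12$. Then $h_i$ and $h_j$ would both be positive on the unit ball around $x(10\nu_i+10\nu_j)$. Since $U_i\cap U_j=\emptyset$, this would contradict Lemma~\ref{l:basic}(1).

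Relabel so that $h_i(x)\le-4$ for $i\ge3$. For these $i$ we have $h_i\le-1$ on $B(x,3)$, so
$$|B(x,3)\setminus(U_1\cup U_2)|\lesssim s^2.$$
Let $h=h_1$, and let $D$ be the union of this set with $B(x,3)\cap(U_1\sd\{h>0\})$. Then $\int_D|h|\lesssim s^2$.

Let $W\subset B(x,3)$ be a ball of radius at most $1$ which is centered on $\Sigma$ and misses $\{h=0\}$. If $h>0$ on $W$, then $W\setminus U_1\subset D$. If $h<0$ on $W$, then $W\setminus U_2\subset D$. In both cases,
\begin{equation}\label{e:WD}
|W\cap D|\ge\kappa|W|.
\end{equation}

If $|h(x)|>2$, we apply \eqref{e:WD} to a ball of radius $\frac14$ centered on $\Sigma\cap B(x,\frac32)$. This gives $s^2\gtrsim\kappa$, and \eqref{e:betab} follows. Suppose that $|h(x)|\le2$. Let $y\in B(x,1)$ be in the shadow of $\Sigma$ relative to $\{h=0\}$, and let $t=|h(y)|\le3$. Choose $p\in\Sigma$ with $d(y,p)<t/2$, and let $W=B(p,t/8)$. Every $q\in W$ satisfies $|h(q)|\approx t$ and $d(q,y)<2|h(q)|$. By \eqref{e:WD},
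$$|h(y)|\lesssim_\kappa\int_D|h(q)|^{-m}\,\one_{\{d(q,y)<2|h(q)|\}}\ud q.$$
Integrating in $y$ gives $\beta_\Sigma(x,1)^2\lesssim_\kappa\int_D|h|\lesssim s^2$.
\end{proof}

The estimate \eqref{e:lower} shows that $\cH^m|_\Sigma\lesssim_\kappa\sum_iP(U_i,\cdot)$. By Theorem~\ref{t:fss}, separating surfaces of finite area are therefore rectifiable.

\begin{remark}\label{r:cly}
Let $\Gamma$ be an entire intrinsic $\lambda$--Lipschitz graph and let $B$ be a ball of radius $R$. Then $(\Gamma\cap B)\cup\partial B$ is a separating surface of area $\lesssim_\lambda R^m$, with $\kappa$ depending on $\lambda$. Since $\Gamma$ is Ahlfors regular, Lemma~\ref{l:shadow}(2) bounds its usual $L_2$ $\beta$--number on $B(x,r)$ by a multiple of $\beta_\Gamma(x,2r)$. So Theorem~\ref{t:tst}(2) implies the strong geometric lemma of \cite{CLY}. By \cite[Theorem 1.2]{CLY2}, Theorems~\ref{t:tst}(2) and \ref{t:per} both fail in $\H_1$.
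\end{remark}

\subsection{Constructing a surface}

We now prove Theorem~\ref{t:tst}(1). Rescale so that $\diam E=\frac12$, and use the nodes of Section~\ref{s:reif}. Let $\lambda=1/(4C_0)$. We will choose small constants $\rho$, $\eta$, $\tau$, $\eta_1$ in this order, depending only on $n$, with $\eta$ as in Proposition~\ref{p:reif}. For each node $Q$, let $\beta_Q=\beta_E(x_Q,30r_Q)$, and let $h_Q$ attain the infimum. Comparing with the balls $B(x,r)$ for $x\in B_Q$ and $40r_Q\le r\le80r_Q$, we find
$$1+\sum_Q\beta_Q^2r_Q^m\lesssim\cJ(E).$$

We first mark the nodes at which $E$ is too rough or too sparse to determine a plane. Fix $N$ and consider the nodes of generation at most $N$. Working upward from generation $N$, we define weights $w(Q)$ as follows. Let $s(Q)$ be the sum of the weights of the children of $Q$, with $s(Q)=0$ in generation $N$. We call $Q$ \emph{rough} if $\beta_Q>\eta_1$ or if $Q$ is the root. We call $Q$ \emph{marked} if it is rough or if $s(Q)<\lambda r_Q^m$. Let
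$$w(Q)=\begin{cases}r_Q^m&\text{if $Q$ is marked,}\\ \min\{r_Q^m,s(Q)\}&\text{otherwise.}\end{cases}$$
Let $\cL(Q)$ be the set of maximal marked strict descendants of $Q$. If $Q$ is unmarked, then $\cL(Q)$ is the set of leaves of the largest tree $T(Q)$ of unmarked nodes with top $Q$. Let
$$\gamma_Q=\min\Big\{1,\sum_{S\in\cL(Q)}(r_S/r_Q)^{m+2}\Big\}.$$

\begin{lemma}\label{l:plane}
Suppose that $\rho$ is small enough. Let $Q$ be unmarked, and let $h,h'$ be height functions such that $\beta=\beta_E(x_Q,4r_Q;h)+\beta_E(x_Q,4r_Q;h')$ is small in terms of $\rho$. Then for all $\tau\in(0,1)$,
$$\min_\pm\|h\mp h'\|_{x_Q,r_Q}^2\lesssim_\rho\tau^{-m}\beta^2+\tau^2\gamma_Q.$$
\end{lemma}
\begin{proof}
Rescale so that $r_Q=1$. Place the mass $w(Q)\in[\lambda,1]$ at $Q$. At each node of $T(Q)$, divide the mass among the children in proportion to their weights. This produces a measure $\mu$ on the centers of the nodes in $\cL(Q)$. The mass that passes through a node $R$ is at most $w(R)\le r_R^m$. Consequently, for all $y$ and $s$, the leaves with $r_S\le s$ and $x_S\in B(y,s)$ have total mass $\lesssim_\rho s^m$.

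The leaves with $|h(x_S)|\le\tau r_S$ contribute at most $\tau^2\gamma_Q$ to $\int h^2\ud\mu$. Any other leaf with $x_S\in B(y,|h(y)|)$ has $r_S\le2|h(y)|/\tau$. So Lemma~\ref{l:shadow}(2) applies to the rest of $\mu$ with $\Lambda\lesssim_\rho\tau^{-m}$. The same holds for $h'$, and
\begin{equation}\label{e:l2}
\int(h^2+h'^2)\ud\mu\lesssim_\rho\tau^{-m}\beta^2+\tau^2\gamma_Q.
\end{equation}

Choose the sign of $h'$ so that $\nu_h\cdot\nu_{h'}\ge0$. If $h-h'$ is constant, we are done. Otherwise it is a multiple of a height function $g$ with $|\nu_g\cdot\nu_h|\le1/\sqrt2$. By Lemma~\ref{l:shadow}(1), every child $R$ of $Q$ has $|h(x_R)|\le\rho$. If also $|g(x_R)|\le3\rho$, then $B_R$ lies in
$$B(x_Q,2)\cap\{|h|\le4\rho\}\cap\{|g|\le4\rho\},$$
a set of measure $\lesssim\rho^2$. There are $\lesssim\rho^{1-m}$ such children, so they carry mass $\lesssim\rho$. We take $\rho$ so small that this mass is at most $\lambda/2$. The leaves that come from the other children satisfy $|g(x_S)|\ge\rho$, and hence $|g(x_S)|\gtrsim\rho\|g\|_{x_Q,1}$. Therefore $\|h-h'\|_{x_Q,1}^2\lesssim_\rho\int(h-h')^2\ud\mu$, and \eqref{e:l2} completes the proof.
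\end{proof}

We now fix $\rho$ and $\eta$ and stop recording the dependence on them. For unmarked $Q$, define $\alpha_Q$ by \eqref{e:alpha} with the maximum over all unmarked neighbors. This dominates the corresponding number for any tree of unmarked nodes. Applying Lemma~\ref{l:plane} at each unmarked neighbor $Q'$, to the functions $h_Q$ and $h_{Q'}$, gives
$$\alpha_Q^2\lesssim\sum_{Q'}\big(\tau^{-m}(\beta_Q^2+\beta_{Q'}^2)+\tau^2\gamma_{Q'}\big).$$
If $\tau$ and then $\eta_1$ are small, this and Lemma~\ref{l:shadow}(1) show that every tree of unmarked nodes is $\eta$--coherent. Let $M$ be the sum of $r_S^m$ over the marked nodes, which is finite. Summing a geometric series over the ancestors of each marked node gives $\sum_Q\gamma_Qr_Q^m\lesssim M$. So
\begin{equation}\label{e:sumalpha}
\sum_{Q\text{ unmarked}}\alpha_Q^2r_Q^m\lesssim\tau^{-m}\cJ(E)+\tau^2M.
\end{equation}

Every marked node except the root lies in $\cL(S)$ for exactly one marked node $S$. Let $\mathcal F(S)$ be the set of maximal strict descendants $R$ of $S$ with $w(R)=r_R^m$. The nodes strictly between $S$ and $\mathcal F(S)$ are unmarked and satisfy $w=s$. Therefore
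$$\sum_{R\in\mathcal F(S)}r_R^m=s(S).$$
This is $\lesssim r_S^m$ if $S$ is rough, and it is less than $\lambda r_S^m$ otherwise. Each element of $\cL(S)$ either lies in $\mathcal F(S)$ or is a leaf of $T(R)$ for an unmarked $R\in\mathcal F(S)$. These trees are pairwise disjoint as $S$ and $R$ vary. By \eqref{e:reif} and \eqref{e:sumalpha},
$$M\le1+C\sum_{S\text{ rough}}r_S^m+C_0\lambda M+C\tau^{-m}\cJ(E)+C\tau^2M.$$
The sum over the rough nodes is $\lesssim\eta_1^{-2}\cJ(E)$, and $C_0\lambda=\frac14$. We take $\tau$ so small that $C\tau^2\le\frac14$ and conclude that
\begin{equation}\label{e:packing}
\sum_{S\text{ marked}}r_S^m+\sum_{Q\text{ unmarked}}\alpha_Q^2r_Q^m\lesssim\cJ(E),
\end{equation}
uniformly in $N$.

Let $N\to\infty$ along a subsequence on which each node is eventually always marked or eventually always unmarked. The functions $h_Q$ do not depend on $N$, so each $\alpha_Q$ is eventually constant. We obtain a marking of all the nodes such that \eqref{e:packing} holds and every tree of unmarked nodes is $\eta$--coherent.

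\begin{proof}[Proof of Theorem~\ref{t:tst}(1)]
Let $\Sigma$ be the union of $\overline E$ and the following \emph{pieces}.
\begin{itemize}
\item For each marked node $S$, the sphere $\partial B(x_S,r_S)$. Its \emph{size} is $r_S$.
\item For each maximal tree $T$ of unmarked nodes, with top $R$, the set
$$\big(\Gamma_T\cap B(x_R,5r_R)\big)\cup\partial B(x_R,5r_R).$$
Its size is $r_R$.
\end{itemize}
A piece of size $s$ is compact and lies within $5s$ of $E$, and only finitely many pieces have size greater than a given positive number. So $\Sigma$ is compact, and $\diam\Sigma\le11$.

Each top $R$ is a child of a marked node. By \eqref{e:reif} and \eqref{e:packing}, the pieces have total area $\lesssim\cJ(E)$. Outside an $\cH^m$--null set, each point of $\overline E$ is the limit of a branch which eventually stays in one tree $T$. By Proposition~\ref{p:reif}(1), such a point lies in $\Gamma_T\cap B(x_R,5r_R)$. Thus $\cH^m(\Sigma)\lesssim\cJ(E)$.

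It remains to check separation. We must show that every component of $\H_n\setminus\Sigma$ misses a definite proportion of $B(p,r)$ when $p\in\Sigma$ and $r\le11$. Suppose first that $p$ lies on a piece of size at least $r$. If the sphere of that piece meets $B(p,r/2)$, the claim follows from the corresponding property of spheres. Otherwise $p\in\Gamma_T$ and $B(p,r/2)\subset B(x_R,5r_R)$. A component that meets $B(p,r/2)$ lies in $B(x_R,5r_R)$, so $G$ has constant sign on it, and the claim follows from Proposition~\ref{p:reif}(2).

In general, it suffices to find a piece of size $\gtrsim r$ that meets $B(p,r/2)$. If $p$ lies on no piece of size at least $r/100$, then $d(p,E)\le r/20$. Choose a node $Q$ with $\rho r/100<r_Q\le r/100$ and $d(p,x_Q)\le r/10$. If $Q$ is marked, we take its sphere. If $Q$ lies in a maximal tree $T$, then $\Gamma_T$ meets $B(x_Q,r_Q)$ by Proposition~\ref{p:reif}(1) and (2), and we take the piece of $T$.
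\end{proof}

\section{Carleson's square function}\label{s:eps}

From now on $n\ge2$. In this section we prove Theorem~\ref{t:eps}, using the following lemma from Section~\ref{s:two}.

\begin{lemma}\label{l:two}
Let $c>0$, $K>8$ and $c\le d(x,x')\le4$. There is a height function $h$ with $h(x)=0$ and
$$\big|D_h\cap B(x,K)\setminus B(x,8)\big|\lesssim_{c,K}\int_4^{K+4}\big(\varepsilon(x,r)+\varepsilon(x',r)\big)\ud r.$$
\end{lemma}

A vertical plane through $x$ meets the spheres around $x$ transversally, so
\begin{equation}\label{e:sphere}
\sigma_{x,r}(\{|h|\le t\})\lesssim tr^{m-1}\qquad\text{if }h(x)=0.
\end{equation}
Note also that $\{hh'<0\}\subset D_h\cup D_{h'}$, because $\Omega^+$ and $\Omega^-$ are disjoint.

\begin{proof}[Proof of Theorem~\ref{t:eps}(1)]
Fix $\rho\le\frac1{100}$ with $2C_0\rho^m\le\frac12$, and let $K=100/\rho$. Let $\eta$ be as in Proposition~\ref{p:reif}, and let $\delta$ be small in terms of $\rho$ and $\eta$. The set $\cE$ is a countable union of sets $E$ which, after rescaling, satisfy
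$$\diam E<1\qquad\text{and}\qquad\int_0^{2K}\varepsilon(x,r)^2\,\frac{\ud r}r\le\delta\quad\text{for all }x\in E.$$
Fix such a set and form its nodes. Let $f_k(x)=\int_{r_k}^{2Kr_k}\varepsilon(x,r)^2\ud r/r$, so that $\sum_kf_k\lesssim\delta$ on $E$. Call a node \emph{sparse} if it has only one child.

Let $Q$ be a node of generation $k$ that is not sparse. Let $A_Q=B(x_Q,Kr_k)\setminus B(x_Q,10r_k)$, and let $h_Q$ attain the minimum
$$a_Q=\min_hr_k^{-m-1}|D_h\cap A_Q|.$$
By Lemma~\ref{l:two} and the Cauchy--Schwarz inequality, if $x,x'\in E\cap B(x_Q,2r_k)$ and $d(x,x')\ge r_{k+1}/3$, then there is an $h$ with $h(x)=0$ and
\begin{equation}\label{e:aQ}
a_Q^2\le\big(r_k^{-m-1}|D_h\cap A_Q|\big)^2\lesssim_\rho f_k(x)+f_k(x')\lesssim\delta.
\end{equation}
For any $x\in E\cap B(x_Q,2r_k)$, the center of one of the children of $Q$ can serve as $x'$. Apply Lemma~\ref{l:basic}(3) to $h$ and $h_Q$ on a ball of radius $r_k$ which is centered on $\{h=0\}$ and contained in $A_Q$. This gives $|h_Q(x)|\lesssim_\rho\sqrt\delta\,r_k$. If $Q'$ is a neighbor of $Q$ that is not sparse, then $A_Q\cap A_{Q'}$ contains $B(x_Q,70r_k)\setminus B(x_Q,40r_k)$, and the same argument gives
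$$\|h_Q-h_{Q'}\|_{x_Q,5r_k}\lesssim_\rho a_Q+a_{Q'}.$$
So every tree $T$ without sparse nodes is $\eta$--coherent, no signs need to be changed, and $\sum_T\alpha_Q^2r_Q^m\lesssim_\rho\sum_Ta_Q^2r_Q^m$.

Suppose first that $T$ is finite, with top $R$. Let $N$ exceed the generations in $T$, and for $p\in\H_n$ let $\xi(p)$ be a nearest point of $\cN_N$. Let $Q\in T$ have generation $k$, and let $S,S'$ be two of its children. If $p\in B_S$, then $\xi(p)\in B(x_S,r_S/3)$, and likewise for $S'$. So \eqref{e:aQ} applies to $\xi(p)$ and $\xi(p')$ for all $p\in B_S$ and $p'\in B_{S'}$. By Proposition~\ref{p:reif}(3),
$$a_Q^2r_Q^m\lesssim_\rho\int_{B_S\cup B_{S'}}f_k(\xi(p))\ud P_T(p).$$
The balls $B_S$ of one generation are disjoint. By Proposition~\ref{p:reif}(4),
$$\sum_{Q\in T}a_Q^2r_Q^m\lesssim_\rho\delta\,P_T(B(x_R,10r_R))\lesssim_\rho\delta\Big(r_R^m+\sum_{Q\in T}a_Q^2r_Q^m\Big).$$
For small $\delta$ this gives $\sum_Ta_Q^2r_Q^m\lesssim_\rho\delta r_R^m$. The bound extends to infinite trees by exhaustion. By \eqref{e:reif}, the leaves of any tree without sparse nodes satisfy $\sum r_S^m\le2C_0r_R^m$.

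The only child of a sparse node $S$ is either sparse or the top of a maximal tree without sparse nodes. So the maximal sparse strict descendants $S'$ of $S$ satisfy
$$\sum r_{S'}^m\le2C_0\rho^mr_S^m\le\tfrac12r_S^m.$$
The sparse nodes with no sparse strict ancestor contribute at most $2C_0$. Hence the sum of $r_S^m$ over all sparse nodes is finite. It follows that $\cH^m$--almost every $x\in E$ is the limit of a branch $(Q_k)$ which eventually stays in one of the countably many maximal trees $T$. Such a point lies in the rectifiable set $\Gamma_T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:eps}(3)]
We continue with the same notation. By Theorem~\ref{t:fss}, at almost every such $x\in\Gamma_T$ the set $\{G>0\}$ blows up to a half-space $\{h>0\}$ with $h(x)=0$. By Proposition~\ref{p:reif}(1) and Lemma~\ref{l:basic}(3), $\|h-h_{Q_k}\|_{x,r_k}\lesssim_\rho\eta$ for large $k$. Therefore $|D_h\cap A_{Q_k}|\lesssim_\rho\eta r_k^{m+1}$. The annuli $A_{Q_k}$ cover a punctured neighborhood of $x$, so the upper density of $D_h$ at $x$ is $\lesssim_\rho\eta$. Keep $\rho$ fixed, let $\eta\to0$ along a sequence, and take a limit point of the resulting functions $h$. We find that for $\cH^m$--almost every $x\in\cE$ there is an $h$ such that $h(x)=0$ and $D_h$ has density $0$ at $x$.

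Fix such $x$ and $h$, and let $\lambda\in(0,1)$. Suppose that $p$ is close to $x$ and that $h(p)>\lambda t$, where $t=d(x,p)$. If $B(p,\lambda t/2)$ contained a point $q\notin\Omega^+\cup\Omega^-$, then $D_h$ would occupy a proportion at least $\kappa$ of $B(q,\lambda t/2)$. This is impossible for small $t$. So the connected set $B(p,\lambda t/2)$ lies in $\Omega^+$ or in $\Omega^-$. In the second case it would lie in $D_h$, which is also impossible. Thus $p\in\Omega^+$. The other cone is treated in the same way, so $x$ is a tangent point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:eps}(2)]
For a unit vector $\nu$, let $C^\pm=\{p:\pm\nu\cdot\pi(p)>\|p\|/2\}$. These are open semigroups, and $C^-=(C^+)^{-1}$. The tangent points are covered by countably many compact sets $F$, for each of which there are $\nu$ and $r_0\ge10\diam F$ such that
$$xC^\pm\cap B(x,r_0)\subset\Omega^\pm\qquad\text{for all }x\in F.$$
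Fix such a set $F$ and a point $x_0\in F$. Let $U^\pm=FC^\pm$ and $V=B(x_0,r_0)\setminus(U^+\cup U^-)$. Then $U^\pm\cap B(x_0,r_0/2)\subset\Omega^\pm$, so in $B(x_0,r_0/2)$,
\begin{equation}\label{e:Dsplit}
D_h\subset(U^+\sd\{h>0\})\cup V.
\end{equation}

Since $U^+C^+\subset U^+$, the derivative of $\one_{U^+}$ along each horizontal vector in $C^+$ is a nonnegative measure. Testing against bump functions gives $P(U^+,B(p,r))\lesssim r^m$ for all $p$ and $r$. Since $\Omega^+\cap\Omega^-=\emptyset$, the set $F$ misses $U^+$. Hence $xC^+\subset U^+$ and $xC^-\cap U^+=\emptyset$ for all $x\in F$. In particular, $F\subset\partial_*U^+$, and
\begin{equation}\label{e:upper}
\cH^m(F\cap B(p,r))\lesssim r^m.
\end{equation}

We first treat $V$. We have $p(\pm t\nu)\in U^\pm$ whenever $t>3d(p,F)$. So if a line $t\mapsto q(t\nu)$ meets $V$ in a set of length $\ell$, then $d(\cdot,F)\ge\ell/6$ on that set. By Fubini's theorem and \eqref{e:upper},
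$$\int_F\int_V\frac{\ud p}{d(x,p)^{m+1}}\ud\cH^m(x)\lesssim\int_V\frac{\ud p}{d(p,F)}<\infty.$$
Thus for almost every $x\in F$, the bounded function $r^{-m}\sigma_{x,r}(V)$ is integrable, and hence square integrable, against $\ud r/r$.

Next let $b=b_{U^+}$ and $s_k=2^{-k}r_0/10$. Theorem~\ref{t:per}, applied to $U^+\cap B(x_0,r_0)$, and \eqref{e:upper} show that $\sum_kb(x,s_k)^2<\infty$ for almost every $x\in F$. Fix such an $x$, write $b_k=b(x,s_k)$, and let $h_k$ be optimal. Both $U^+$ and its complement occupy a definite proportion of every ball around $x$. So for large $k$, Lemma~\ref{l:basic}(1) and (3) give $\|h_k-h_{k+1}\|_{x,s_k}\lesssim b_k$. Since $h_k(x)\to0$,
$$|h_k(x)|/s_k\lesssim c_k:=\sum_{j\ge0}2^{-j}b_{k+j},\qquad\text{and}\qquad\sum_kc_k^2<\infty.$$
Let $g_k=h_k-h_k(x)$ and $A_k=U^+\sd\{g_k>0\}$. By Lemma~\ref{l:basic}(2), $b(x,s_k;g_k)\lesssim c_k$. By \eqref{e:sphere}, $\sigma_{x,r}(A_k)^2\lesssim r^{m-1}\int_{A_k}|g_k|\ud\sigma_{x,r}$. Hence
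$$\int_{s_{k+1}}^{s_k}\big(r^{-m}\sigma_{x,r}(A_k)\big)^2\,\frac{\ud r}r\lesssim c_k^2.$$
Together with \eqref{e:Dsplit}, this shows that almost every $x\in F$ belongs to $\cE$.
\end{proof}

\section{Spheres with two centers}\label{s:two}

It remains to prove Lemma~\ref{l:two}. We translate so that $x=\zero$, and we write $N(p)=\|p\|$ and $N'(p)=d(x',p)$. The geometric input is that a vertical plane through $\zero$ is determined by its intersection with a suitable pair of spheres. In Euclidean space this fails, because the intersection of two spheres lies in a hyperplane.

\begin{lemma}\label{l:span}
Let $0<\|x'\|\le4$ and $s\ge8$, let $\nu$ be a unit vector, and let
$$M=\{N=s\}\cap\{\nu\cdot\pi=0\}.$$
The function $N'|_M$ has a regular level set whose projection affinely spans $\nu^\perp$.
\end{lemma}
\begin{proof}
The set $M$ is the boundary of a strictly convex body in $\nu^\perp\times\R$, and $N'$ is real analytic on it. Suppose that the lemma fails. Then every nonempty regular level set lies in a section $M\cap\pi^{-1}(H)$, where $H$ is an affine hyperplane of $\nu^\perp$. The level set is a closed manifold of dimension $2n-2$. The section is then a sphere of the same dimension, and it is connected because $n\ge2$. So every nonempty regular level set \emph{equals} such a section.

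Either $N'|_M$ is constant or its regular level sets are dense in $M$. In both cases $N'|_M$ is invariant under $(w,z)\mapsto(w,-z)$. Write $x'=(v,z')$. Then
$$N'(w,z)^4=|w-v|^4+16\big(z-z'-\omega(v,w)/2\big)^2.$$
The invariance forces $z'=0$ and $\omega(v,\cdot)=0$ on $\nu^\perp$. Thus $v\ne0$, and $\nu^\perp$ is the symplectic complement of $v$, which contains $v$. On $M$ we now have
$$N'(w,z)^4-s^4=(|v|^2-2v\cdot w)\,(|w-v|^2+|w|^2).$$
This function is not constant, so it takes some nonzero regular value. The corresponding level set is invariant under the orthogonal maps of $\nu^\perp$ that fix $v$. Since $\dim\nu^\perp\ge3$, its hyperplane $H$ is orthogonal to $v$. On this section the first factor is a nonzero constant and the second factor is not constant. This is a contradiction.
\end{proof}

Let $I=[8,K]$, and abbreviate $\|\cdot\|_{\zero,1}$ to $\|\cdot\|_*$. On the open set where $\ud N$ and $\ud N'$ are independent, the coarea formula disintegrates Haar measure into measures $\sigma^{s,t}$ on $\{N=s,\ N'=t\}$ with smooth positive densities. For every $s$ we have $\int\sigma^{s,t}\ud t\le\sigma_{\zero,s}$.

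\begin{lemma}\label{l:stable}
There is a $\theta\in(0,1)$, depending on $c$ and $K$, with the following property. For every $x'$ with $c\le\|x'\|\le4$, every $s_0\in I$ and every unit vector $\nu$, there is a $t_0$ such that
$$\sigma^{s,t}(\{hh'<0\})\ge\theta\min\{1,\|h-h'\|_*\}$$
whenever $|s-s_0|<\theta$, $|t-t_0|<\theta$, and $h,h'$ are height functions with $\|h-\nu\cdot\pi\|_*<\theta$.
\end{lemma}
\begin{proof}
The parameters $(x',s_0,\nu)$ range over a compact set, so it suffices to prove the estimate uniformly near one value of them. Let $t_0$ be the level given by Lemma~\ref{l:span} for that value. For $(x',s,t,h)$ near $(x',s_0,t_0,\nu\cdot\pi)$, the set
$$\Gamma=\{N=s,\ N'=t,\ h=0\}$$
is a compact manifold along which $\ud N$, $\ud N'$ and $\ud h$ are independent. It depends smoothly on the parameters, and its projection spans $\pi(\{h=0\})$. So $g\mapsto\int_\Gamma|g|$ is a norm on the affine functions of $\pi$ modulo multiples of $h$, uniformly in the parameters. Since $h$ and $h'$ have unit gradients,
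$$\int_\Gamma\min\{1,|h'|\}\gtrsim\min\{1,\min_\pm\|h\mp h'\|_*\}.$$

A tubular neighborhood of $\Gamma$ in $\{N=s,\ N'=t\}$ is foliated by arcs of uniform length, and $h$ changes sign where each arc crosses $\Gamma$. On the arc through $q\in\Gamma$, the function $h'$ keeps the sign of $h'(q)$ for a length $\gtrsim\min\{1,|h'(q)|\}$ in both directions. Therefore $\sigma^{s,t}(\{hh'<0\})\gtrsim\int_\Gamma\min\{1,|h'|\}$. This proves the estimate unless $h'$ is close to $-h$. In that case $hh'<0$ on most of the tubular neighborhood, and the estimate holds as well.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:two}]
Let $a$ be any number larger than the integral in the statement. By \eqref{e:sphere}, $\sigma_{x,r}(D_h)$ is continuous in $\nu_h$. So we can choose almost minimizing height functions $h_s=\nu(s)\cdot\pi$ for $\varepsilon(\zero,s)$ and $h'_t$ for $\varepsilon(x',t)$, measurably in $s$ and $t$, with
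$$\int_I\sigma_{\zero,s}(D_{h_s})\ud s+\int_4^{K+4}\sigma_{x',t}(D_{h'_t})\ud t\lesssim_K a.$$
Let
$$A=\{p:N(p)\in I,\ h_{N(p)}(p)\,h'_{N'(p)}(p)<0\},\qquad F(s)=\sigma_{\zero,s}(A).$$
Each $p\in A$ lies in $D_{h_{N(p)}}$ or in $D_{h'_{N'(p)}}$, so $\int_IF=|A|\lesssim_K a$.

Let $s,\tilde s\in I$ with $|s-\tilde s|<\theta$, and let $t_0$ be given by Lemma~\ref{l:stable} for $s$ and $\nu(s)$. We claim that for $|t-t_0|<\theta$,
$$|\nu(s)-\nu(\tilde s)|\lesssim_\theta\sigma^{s,t}(A)+\sigma^{\tilde s,t}(A).$$
By Lemma~\ref{l:stable}, $\sigma^{s,t}(A)\ge\theta\min\{1,\|h_s-h'_t\|_*\}$. This proves the claim if $\|h_s-h'_t\|_*\ge\theta$. Otherwise Lemma~\ref{l:stable} also applies at the radius $\tilde s$ with $h=h'_t$ and $h'=h_{\tilde s}$, and the claim follows from the triangle inequality. Integrating in $t$, we get
$$|\nu(s)-\nu(\tilde s)|\lesssim_\theta F(s)+F(\tilde s)\qquad\text{whenever }|s-\tilde s|<\theta.$$

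Divide $I$ into equal intervals of length between $\theta/4$ and $\theta/2$, or leave it undivided if it is shorter than that, and average over consecutive intervals. This gives
$$\int_I\int_I|\nu(s)-\nu(\tilde s)|\ud s\ud\tilde s\lesssim_{c,K}|I|\,a.$$
So there is a unit vector $\nu$ with $\int_I|\nu(s)-\nu|\ud s\lesssim_{c,K}a$. Let $h=\nu\cdot\pi$. By \eqref{e:sphere},
$$|D_h\cap\{N\in I\}|\le\int_I\big(\sigma_{\zero,s}(D_{h_s})+C_K|\nu(s)-\nu|\big)\ud s\lesssim_{c,K}a.$$
The left side is continuous in $\nu$, so we may let $a$ decrease to the integral in the statement.
\end{proof}

\end{document}
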